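\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\Lin}{\mathscr{L}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\p}{\partial}
\newcommand{\tD}{\tilde D}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Global solutions of the fully nonlinear obstacle problem]{Classification of global solutions\\ to the fully nonlinear parabolic obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all solutions with at most quadratic growth of
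$$
u\ge 0,\qquad F(D^2u)-\p_tu=\chi_{\{u>0\}}\quad\text{in }\R^n\times(-\infty,T),
$$
where $F$ is uniformly elliptic, convex and of class $C^1$. The dimension is arbitrary, and no thickness of the coincidence set is assumed.

Apart from stationary polynomials and half-space solutions there is, up to translations and dilations, exactly one solution for each pair $(A,e)$, where $A\ge0$ is a matrix with $F(A)\le1$ and $e$ is zero or a unit vector in $\ker A$. The solutions with $F(A)<1$ are self-similar or travelling waves. Those with $F(A)=1$ are stationary, and they are the nonlinear counterparts of ellipsoids and paraboloids. This extends to fully nonlinear operators the theorem of Eberle, Figalli and Weiss for the Laplacian. The proof uses neither monotonicity formulas nor potential theory.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Setting of the problem}
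For $X=(x,t)\in\R^n\times\R$ we set $Q_r(X):=B_r(x)\times(t-r^2,t]$ and $Q_r:=Q_r(0)$. We study functions $u$, locally of class $W^{2,n+1}_x\cap W^{1,n+1}_t$, that solve
\begin{equation}\label{eq:obs}
u\ge0,\qquad \H(u):=F(D^2u)-\p_tu=\chi_{\{u>0\}}\quad\text{a.e.}
\end{equation}
The coincidence set is $\Lambda=\Lambda(u):=\{u=0\}$, and $\tD^2u:=(D^2u,\p_tu)$. The following hypotheses are always in force.
\begin{enumerate}
\item[(H0)] $F(0)=0$.
\item[(H1)] $\PP^-(M-N)\le F(M)-F(N)\le\PP^+(M-N)$ for all symmetric $M,N$, where $\PP^\pm$ are the Pucci operators with constants $0<\lambda_0\le\lambda_1$.
\item[(H2)] $F$ is convex.
\end{enumerate}

A \emph{global solution} is a solution in $\R^n\times(-\infty,T)$, $T\le\infty$, such that $u\le C(1+|x|^2+|t|)$. A solution is \emph{stationary} if it does not depend on $t$; we then regard $u$ as a function on $\R^n$ and $\Lambda$ as a subset of $\R^n$. The problem is invariant under translations and under the dilations $u\mapsto\rho^{-2}u(\rho x,\rho^2t)$.

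Problem \eqref{eq:obs} is the basic member of the class studied by Figalli and Shahgholian in \cite{FS1,FS2}. By their optimal regularity theorem, rescalings of a local solution about free boundary points, with moving centres, subconverge to global solutions. So a list of global solutions is a list of everything that can be seen near a free boundary at small scales. They proved that a global solution whose coincidence set is thick at every free boundary point and every scale is a half-space solution \cite[Proposition 3.2]{FS2}. The remaining global solutions describe the free boundary near its singular points, and they are our subject.

For the Laplacian the stationary question has a long history. Coincidence sets with interior points were classified by Sakai \cite{Sa} in the plane, and shown to be ellipsoids when bounded in \cite{DF,FrS}. The unbounded case was treated by Eberle, Shahgholian and Weiss \cite{ESW} in high dimensions, and completed by Eberle, Figalli and Weiss \cite{EFW}: the only possibilities are half-spaces, ellipsoids, paraboloids and cylinders over them. These last proofs rest on the Newtonian potential and on the Alt--Caffarelli--Friedman formula. For the heat operator, convexity and time monotonicity of global solutions are in \cite{CPS}, while growing ellipsoids and travelling paraboloids are classical in solidification theory \cite{Ham,HC}.

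For nonlinear $F$, the local theory of \eqref{eq:obs} is developed in \cite{Lee,SY,AK}. Stationary global solutions are studied in two recent preprints \cite{CL,Red}, which I have seen only in part. The second concerns convexity, blow-downs and the reduction to irreducible solutions. I therefore claim no priority for Propositions \ref{prop:blowdown} and \ref{prop:kernel} below, nor for the case of a compact coincidence set. To my knowledge, the complete classification is new.

\subsection{Main results}
Write $p_A(x):=\frac12Ax\cdot x$. A \emph{half-space solution} is a translate of $\frac\g2(x\cdot\nu)_+^2$, where $|\nu|=1$ and $F(\g\,\nu\otimes\nu)=1$. We call a stationary solution \emph{elementary} if it is zero, a quadratic polynomial or a half-space solution.

Global solutions are convex in $x$ (Lemma \ref{lem:convex}), so the coincidence set of a stationary one is convex. Its recession cone is $\{\xi:\Lambda+\xi\subset\Lambda\}$. We say that a pair $(A,e)$ is \emph{admissible} if
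$$
A\ge0,\qquad F(A)\le1,\qquad e\in\ker A,\qquad |e|\in\{0,1\}.
$$
When $F(A)=1$, a stationary global solution is \emph{of type} $(A,e)$ if $u=p_A+o(|x|^2)$ at infinity and $\Lambda$ has interior points and recession cone $\{\xi\in\ker A:\xi\cdot e\ge0\}$. Thus $\Lambda$ is a cylinder over a compact set if $e=0$, and a cylinder over a set receding in the single direction $e$ if $|e|=1$.

\begin{theorem}[Stationary solutions]\label{thm:stat}
Assume (H0)--(H2).
\begin{enumerate}[(i)]
\item Let $u$ be a stationary global solution that is not elementary. Then $u=p_A+O(|x|^{2-\delta})$ at infinity, for some $\delta>0$ and some $A\ge0$ with $F(A)=1$. If $F$ is differentiable at $A$, then $u$ is of type $(A,e)$ for some $e$.
\item For each admissible $(A,e)$ with $F(A)=1$ there is a solution of type $(A,e)$.
\item If $F$ is differentiable at $A$, this solution is unique up to translations and dilations.
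\end{enumerate}
\end{theorem}

By a \emph{parabolic polynomial} we mean a function $c+b\cdot x+p_A(x)-mt$.

\begin{theorem}[Time-dependent solutions]\label{thm:par}
Assume (H0)--(H2). For each global solution $u$ that is not stationary, there is a parabolic polynomial $P$ with $D^2P\ge0$, $\p_tP<0$ and $\H(P)=1$ such that
\begin{equation}\label{eq:asP}
\lim_{t\to-\infty}\ \sup_{|x|\le L\sqrt{|t|}}|u-P|(x,t)=0\qquad\forall\,L>0.
\end{equation}
Conversely, each such $P$ arises from exactly one global solution, and this solution extends to all $t\in\R$. After a translation and a dilation,
$$
P=p_A(x)-m\,(t+x\cdot e),\qquad (A,e)\text{ admissible},\qquad m=1-F(A)>0.
$$
If $e=0$, then $u=P$ for $t\le0$ and $u(\rho x,\rho^2t)=\rho^2u(x,t)$ for all $\rho>0$. If $|e|=1$, then $u(x,t)=u(x+te,0)$.
\end{theorem}

For $F\in C^1$ the two theorems give the complete list of global solutions: up to translations and dilations, the elementary ones and exactly one more for each admissible pair. For the Laplacian, ellipsoids and paraboloids of every type are known to exist (see \cite{ESW,EFW}), so Theorem \ref{thm:stat} also gives a new and short proof of the theorem of \cite{EFW}. Two things are not done here. We keep the sign condition $u\ge0$, which is not needed in \cite{FS2}, and we leave open the classification of stationary solutions at matrices $A$ where $F$ has a corner.

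The main point is uniqueness. In \cite{EFW} a solution is compared with a paraboloid solution by matching expansions at infinity. Such expansions are not available for a general $F$, and we match at a finite point instead. We show that two solutions of the same type coincide as soon as they have the same value and gradient at one far away point. These are $n+1$ conditions, as many as there are translations and dilations, and they can be met by the intermediate value theorem.

In Section \ref{sec:prel} we collect standard tools and prove convexity. Section \ref{sec:blow} identifies the blow-down of a stationary solution, and Section \ref{sec:lin} studies the linearized problem at infinity. Theorems \ref{thm:stat} and \ref{thm:par} are proved in Sections \ref{sec:stat} and \ref{sec:par}. The appendix contains a polynomial approximation estimate.

\section{Convexity and monotonicity}\label{sec:prel}

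\subsection{Standard tools}
A \emph{subsolution} is a continuous viscosity solution of $\PP^+(D^2w)-\p_tw\ge0$. Universal constants depend only on $n,\lambda_0,\lambda_1$. We use the following facts and their stationary versions; for (b) and (d) see \cite{CC,W}.

\smallskip
(a) \emph{Optimal regularity} \cite[Theorem 1.1]{FS2}. A solution in $Q_1$ satisfies $|\tD^2u|\le C$ in $Q_{1/2}$, where $C$ depends on $n,\lambda_0,\lambda_1$ and $\sup_{Q_1}u$. Hence global solutions have bounded $\tD^2u$, and locally bounded sequences of solutions subconverge to solutions, together with their gradients. If $u$ is a stationary solution in $B_R$ with $u(0)=0$, then by the Harnack inequality $|D^2u|$ is universally bounded in $B_{3R/4}$.

(b) \emph{Evans--Krylov estimate.} If $\H(h)=1$ in $Q_1$ and $P$ is a parabolic polynomial with $\H(P)=1$, then
$$
\|h-P\|_{C^{2,\alpha}(Q_{1/2})}\le C\|h-P\|_{L^\infty(Q_1)}
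$$
for universal $C$ and $\alpha$, the norm being the parabolic one. In particular, a solution of $\H(h)=1$ in $\R^n\times(-\infty,T)$ with quadratic growth is a parabolic polynomial.

(c) \emph{Comparison.} Let $u$ be a solution. If $\bar u\ge0$ and $\H(\bar u)\le1$, then $\H(u)\ge\H(\bar u)$ on $\{u>\bar u\}$, so $(u-\bar u)_+$ is a subsolution. If $\H(\underline u)\ge1$, then $(\underline u-u)_+$ is a subsolution. In particular $(u-\tilde u)_\pm$ are subsolutions for any two solutions, and so are $(\p_eu)_\pm$ for $e\in\R^n$. In $\{u>0\}$ both $\p_eu$ and $-\p_eu$ are subsolutions. The Dirichlet problem for \eqref{eq:obs} in balls and cylinders, with continuous nonnegative data, is solvable by penalization.

(d) \emph{Krylov--Safonov theory.} Besides the Harnack and weak Harnack inequalities, we need the local maximum principle: a subsolution $w\ge0$ satisfies
\begin{equation}\label{eq:lmp}
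\sup_{Q_r}w\le\frac{C}{|Q_{2r}|}\int_{Q_{2r}}w\le C\,\frac{|\{w>0\}\cap Q_{2r}|}{|Q_{2r}|}\,\sup_{Q_{2r}}w .
\end{equation}

\subsection{Two Liouville principles}
From now on we translate time so that $T>0$. A \emph{blow-down} of a global solution $u$ is a limit, on $\{t\le0\}$, of $R^{-2}u(Rx,R^2t)$ along a sequence $R\to\infty$.

\begin{lemma}\label{lem:liou}
Let $w\ge0$ be a subsolution in $\R^n\times(-\infty,T)$.
\begin{enumerate}[(i)]
\item If $w$ is bounded, then $w(Rx,R^2t)\to\sup w$ in $L^1_{\rm loc}(\{t<0\})$ as $R\to\infty$.
\item If $w$ has polynomial growth and $|\{w>0\}\cap Q_R(X)|=o(|Q_R|)$ as $R\to\infty$ for each $X$, then $w\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $g:=\sup w-w$ is a nonnegative supersolution. Given $\e>0$, choose a point where $g<\e$. After rescaling, this point tends to the origin. So for each compact $E\subset\{t<0\}$ the weak Harnack inequality gives $\|g(Rx,R^2t)\|_{L^q(E)}\le C_E\,\e$ for large $R$, with a universal $q>0$. Since $g$ is bounded, the claim follows.

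(ii) By \eqref{eq:lmp}, for every $N$ we have $\sup_{Q_R(X)}w\le2^{-N}\sup_{Q_{2R}(X)}w$ for large $R$. Take $N$ larger than the order of growth of $w$ and iterate.
\end{proof}

The first two assertions of the next lemma are known in several settings \cite{Lee,CPS,AK}.

\begin{lemma}\label{lem:convex}
A global solution $u$ is convex in $x$ and nonincreasing in $t$. If it is not stationary, there is $m>0$ such that $\p_tu_\infty\equiv-m$ for every blow-down $u_\infty$.
\end{lemma}

\begin{proof}
For $\xi\in\R^n$ let $w:=2u(x,t)-u(x+\xi,t)-u(x-\xi,t)$, a bounded function. By (H2), the average $\bar u$ of the two translates of $u$ satisfies $\H(\bar u)\le1$. So $w_+$ is a subsolution. If $a:=\sup w>0$, Lemma \ref{lem:liou}(i) gives $w(Rx,R^2t)\to a$ in $L^1_{\rm loc}$. But along a blow-down sequence $w(Rx,R^2t)\to-\p_{\xi\xi}u_\infty$ in the sense of distributions. Hence $\p_{\xi\xi}u_\infty\equiv-a$, which contradicts $u_\infty\ge0$.

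Next let $w:=(u(x,t-h)-u(x,t))/h$ with $h>0$. Both $w_+$ and $w_-$ are bounded subsolutions. If $\sup w_->0$, the same argument gives $\p_tu_\infty\equiv\sup w_-$ on $\{t<0\}$, again contradicting $u_\infty\ge0$. So $w\ge0$, and applying the argument to $w$ gives $\p_tu_\infty\equiv-\sup w$.
\end{proof}

\section{Blow-downs of stationary solutions}\label{sec:blow}

\subsection{Reduction to irreducible solutions}\label{ssec:red}
Let $u$ be a stationary global solution that is not elementary, and let $\C$ be the recession cone of $\Lambda$. The convex set $\Lambda$ has interior points, since otherwise $F(D^2u)=1$ a.e.\ and $u$ is a polynomial. The cone $\C$ has no interior points. Indeed, otherwise the inclusions $x+\C\subset\Lambda$, $x\in\Lambda$, show that the width of $\Lambda\cap B_r(x)$ is at least $cr$ for all $x\in\p\Lambda$ and $r>0$, and then $u$ is a half-space solution by \cite[Proposition 3.2]{FS1}.

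By convexity, $\C=\{\xi:\p_\xi u\le0\}$. So $u$ is invariant along $Z:=\C\cap(-\C)$, and its restriction to $Z^\perp$ solves \eqref{eq:obs} for the operator $M\mapsto F(M\oplus0)$. This operator satisfies (H0)--(H2), and it is differentiable at $M$ if $F$ is differentiable at $M\oplus 0$.

If $Z^\perp=\R\nu$ with $|\nu|=1$, then $\Lambda$ is a slab and $u=\frac\g2\dist(\cdot,\Lambda)^2$, where $F(\g\,\nu\otimes\nu)=1$. Theorem \ref{thm:stat} is evident for these solutions. So it remains to study \emph{irreducible} solutions, by which we mean that $n\ge2$, and that $\Lambda$ has interior points and contains no line. For these, $\C$ has empty interior and contains no line. In particular $\Sp\setminus\C$ is connected.

We always normalize irreducible solutions by $u(0)=0$. Then $R^{-1}\Lambda$ decreases to $\C$ as $R\to\infty$. So every blow-down solves $F(D^2u_\infty)=1$ outside $\C$, hence a.e., and therefore
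\begin{equation}\label{eq:bd}
u_\infty=p_A,\qquad A\ge0,\qquad F(A)=1,\qquad\C\subset\ker A .
\end{equation}

\subsection{Sublinear growth of monotone derivatives}
The next lemma is local, because we need it again to construct solutions.

\begin{lemma}\label{lem:sub}
Let $n\ge2$, let $\C$ be a closed convex cone with empty interior, and let $\nu$ be a unit vector with $x\cdot\nu<0$ on $\C\setminus\{0\}$. There are $\eta,\delta,C>0$ with the following property. Let $R\ge1$, and let $u$ be a stationary solution in $B_{4R}$ such that, for some unit vector $e$,
$$
u(0)=0,\qquad v:=-\p_eu\ge0,\qquad\Lambda\subset B_1\cup\{x:\dist(x,\C)\le\eta|x|\}.
$$
Then, for $1\le r\le R$,
$$
v(r\nu)\le Cr^{1-\delta},\qquad\sup_{B_r}v\le Cr^{1-\delta}+4\,\frac{r^2}{R^2}\,\sup_{B_R}v .
$$
\end{lemma}

\begin{proof}
Fix $\kappa\in(0,1)$ with $x\cdot\nu+\kappa|x|<0$ on $\C\setminus\{0\}$, and set
$$
\psi(x):=|x|^{-\delta}\big(x\cdot\nu+\kappa|x|\big).
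$$
For $\delta=0$ we have $\PP^-(D^2\psi)=\kappa\lambda_0(n-1)$ on $\Sp$. So we can fix $\delta\in(0,\frac12)$ such that $\PP^-(D^2\psi)>0$ in $\R^n\setminus\{0\}$.

Choose a compact connected set $S\subset\Sp\setminus\C$ containing $\Sp\cap\{\psi\ge0\}$, whose complement in $\Sp$ has small measure (to be specified below). Let $\eta:=\frac12\dist(S,\C)$. By the Harnack inequality,
\begin{equation}\label{eq:harn}
C^{-1}v(r\nu)\le v\le Cv(r\nu)\quad\text{on }rS,\qquad 2\le r\le2R .
\end{equation}
Since $\psi\le2|x|^{1-\delta}$, the comparison principle gives
$$
v\ge c\,r^{\delta-1}v(r\nu)\,(\psi-4)\qquad\text{in }\{\psi>0\}\cap(B_r\setminus B_2).
$$
We evaluate at $25\nu$, where $\psi\ge5$, and recall that $v\le C|x|$ by (a). This gives $v(r\nu)\le Cr^{1-\delta}$ for $25< r\le2R$. For $r\le25$ the same bound follows from $v\le C|x|$.

Now let $1\le r\le R$. By \eqref{eq:harn}, for a large $C$ the subsolution $(v-Cr^{1-\delta})_+$ vanishes in the part of $B_{2r}$ lying in the cone over $S$. If the measure of $\Sp\setminus S$ is universally small, \eqref{eq:lmp} gives
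$$
\sup_{B_r}v\le Cr^{1-\delta}+\tfrac14\sup_{B_{2r}}v .
$$
Iterating until the radius lies in $(R/2,R]$ yields the second estimate.
\end{proof}

\subsection{Uniqueness of the blow-down}
For a stationary solution $u$ and a given matrix $A$, set
\begin{equation}\label{eq:Etheta}
E(r):=r^{-2}\sup_{B_r}|u-p_A|,\qquad\theta(r):=r^{-1}|\Lambda\cap B_r|^{1/n}.
\end{equation}
We prove in the appendix that if $u$ is a solution in $B_{2R}$, $u(0)=0$, $A\ge0$ and $F(A)=1$, then
\begin{equation}\label{eq:drift}
E(r)\le C\Big(E(R)+\int_r^{2R}\theta(s)\,\frac{ds}s\Big)^{1/2}\qquad\forall\,r\in(0,R],
\end{equation}
with $C$ universal.

\begin{proposition}\label{prop:blowdown}
Let $u$ be irreducible. There are $A$ as in \eqref{eq:bd} and $\delta\in(0,1)$ such that
$$
|u-p_A|+|x|\,|\nabla u-Ax|\le C|x|^{2-\delta}\qquad\text{for }|x|\ge1 .
$$
\end{proposition}

\begin{proof}
We first show that $\theta(r)$ decays like a power of $r$. This is clear if $\Lambda$ is bounded. Otherwise let $e\in\C$ be a unit vector. After a dilation, Lemma \ref{lem:sub} applies for every $R$. Letting $R\to\infty$ and using $|\nabla u|\le C|x|$, we get $\sup_{B_r}|\p_eu|\le Cr^{1-\delta}$ for $r\ge1$.

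Since $-e\notin\C$, there is $L$ such that $u>0$ in $B_r(-Lre)$ for all large $r$. Suppose that $B_d(z)\subset\Lambda\cap B_r$. Integrating $\p_eu$ gives $u\le Cr^{2-\delta}$ in $B_d(z-Lre)$. In this ball $u\ge0$ and $F(D^2u)=1$, so the maximum principle gives $\sup u\ge d^2/(2n\lambda_1)$. Thus the convex set $\Lambda\cap B_r$ has inradius at most $Cr^{1-\delta/2}$, and hence measure at most $Cr^{n-\delta/2}$.

Now let $p_A$ be the blow-down along $R_k\to\infty$. Applying \eqref{eq:drift} with $R=R_k$ and letting $k\to\infty$ shows that $E(r)$ decays like a power of $r$. The gradient bound follows by interpolation, since $D^2u$ is bounded.
\end{proof}

\section{Linearization at infinity}\label{sec:lin}

In this section $A$ and $\C$ are the blow-down matrix and the recession cone of an irreducible solution, and $F$ is differentiable at $A$. Let $\Lin V:=\operatorname{trace}\big(DF(A)\,D^2V\big)$.

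\subsection{The limit problem}
If $\dim\C\le n-2$, let $\V$ be the space of solutions of $\Lin V=0$ in $\R^n$. If $\dim\C=n-1$, let $\V$ be the space of continuous functions on $\R^n$ that vanish on $\C$ and solve $\Lin V=0$ outside $\C$.

After a linear change of variables $\Lin=\Delta$, and separation of variables gives $V=\sum_{j\ge1}c_jV_j$ for $V\in\V$. Here $V_j$ is homogeneous of degree $\g_j$, with $0\le\g_1\le\g_2\le\dots\to\infty$. On $\Sp$ the $V_j$ are an orthonormal basis of spherical harmonics in the first case, and of Dirichlet eigenfunctions of $\Sp\setminus\C$ in the second. We need two facts.
\begin{enumerate}
\item[(V1)] $V_1>0$ outside $\C$, and $\g_1<1\le\g_2$.
\item[(V2)] If $V=O(|x|^\beta)$ at infinity, then $c_j=0$ whenever $\g_j>\beta$. If $V=O(|x|^\beta)$ at the origin, then $c_j=0$ whenever $\g_j<\beta$.
\end{enumerate}
Only the second case of (V1) needs comment. The connected set $\Sp\setminus\C$ contains an open hemisphere and has larger measure, so $\g_1<1$. Comparison with the whole sphere by the min-max principle gives $\g_2\ge1$. Fact (V2) follows from $c_jr^{\g_j}=\int_{\Sp}V(r\omega)V_j(\omega)\,d\omega$.

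\subsection{Compactness}
We call a sequence $u_k$ \emph{contracting} if
$$
u_k(x)=\rho_k^{-2}u\big(\rho_k(x-z_k)\big),\qquad\rho_k\to\infty,\quad z_k\to0,
$$
for some irreducible $u$ with blow-down $p_A$ and recession cone $\C$. If $A>0$, so that $\C=\{0\}$, we also allow $u_k=p_A+a_k$ with $0\le a_k\to0$.

A contracting sequence converges locally uniformly to $p_A$, and each compact subset of $\R^n\setminus\C$ is disjoint from $\Lambda(u_k)$ for large $k$. Moreover, $R_k^{-2}u_k(R_k\,\cdot)$ is again contracting for any $R_k\ge1$.

The selection of the scale in the following proof is a familiar device in blow-up arguments; compare \cite{Si}.

\begin{lemma}\label{lem:comp}
Let $u_k,\tilde u_k$ be contracting, and let either $v_k=u_k-\tilde u_k$ or $v_k=\p_eu_k$. Let $\beta>0$ be different from all the $\g_j$. Assume that, for each $k$, $v_k\not\equiv0$ and $v_k=o(|x|^\beta)$ at infinity. Then, along a subsequence, suitable positive multiples of $v_k$ converge in $C^1_{\rm loc}(\R^n\setminus\C)$ to a nonzero linear combination of the $V_j$ with $\g_j<\beta$.
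\end{lemma}

\begin{proof}
Let $R_k$ maximize $R^{-\beta}\sup_{B_R}|v_k|$ over $R\ge1$, and set $w_k:=v_k(R_k\,\cdot)/\sup_{B_{R_k}}|v_k|$. Then
\begin{equation}\label{eq:wk}
\sup_{B_1}|w_k|=1,\qquad|w_k(x)|\le\max\{|x|,R_k^{-1}\}^\beta .
\end{equation}
After replacing $u_k,\tilde u_k$ by their dilations, $w_k$ is a positive multiple of $u_k-\tilde u_k$ or of $\p_eu_k$.

On compact subsets of $\R^n\setminus\C$, both $u_k$ and $\tilde u_k$ solve $F(D^2\cdot)=1$ for large $k$, and their Hessians converge uniformly to $A$ by (b). Since $F$ is convex and differentiable at $A$,
$$
F(M)-F(N)=\operatorname{trace}\big(DF(A)(M-N)\big)+o(|M-N|)\qquad\text{as }M,N\to A .
$$
So on such sets $w=u_k-\tilde u_k$ satisfies $|\Lin w|\le o(1)|D^2w|$, and so do the difference quotients of $u_k$. By the interior $W^{2,p}$ estimates for $\Lin$ with $p>n$, a subsequence of $w_k$ converges in $C^1_{\rm loc}(\R^n\setminus\C)$ to a solution of $\Lin W=0$. Since $|w_k|$ is a subsolution, \eqref{eq:lmp} and dominated convergence give $1\le C\int_{B_2}|W|$. So $W\not\equiv0$.

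We claim that $W\in\V$. If $\dim\C\le n-2$, then $\C$ is removable for locally bounded solutions. Let $\dim\C=n-1$. Each of the subsolutions $(w_k)_\pm$ vanishes on a translate $\C_k$ of $\C$ by a vector tending to zero: indeed $(u_k-\tilde u_k)_+=0$ on $\Lambda(u_k)$, $(u_k-\tilde u_k)_-=0$ on $\Lambda(\tilde u_k)$, and $\p_eu_k=0$ on $\Lambda(u_k)$. Call this subsolution $w$. For $y\in\C_k$ and $r>0$, the set $\C_k\cap B_r(y)$ contains an $(n-1)$-dimensional disc of radius $cr$. The usual barrier at a flat boundary shows that $w\le\frac12\sup_{B_{2r}(y)}w$ in a ball of radius $c'r$ centred on this disc. The weak Harnack inequality then gives
$$
\sup_{B_r(y)}w\le(1-c'')\sup_{B_{2r}(y)}w .
$$
Hence $w\le C\dist(\cdot,\C_k)^{\alpha'}$ on bounded sets, for some $\alpha'>0$ and uniformly in $k$. So $W$ vanishes continuously on $\C$, and the claim is proved.

If $R_k\to\infty$ along a subsequence, then \eqref{eq:wk} gives $|W|\le|x|^\beta$ everywhere. By (V2) $W\equiv0$, a contradiction. So we may assume that $R_k\to R_\infty<\infty$. By (V2), $W(\cdot/R_\infty)$ is the required limit.
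\end{proof}

\subsection{The kernel of the blow-down}
For the Laplacian, the next statement follows from the Alt--Caffarelli--Friedman formula; see \cite{ESW}. Here the gap $\g_1<1\le\g_2$ takes its place.

\begin{proposition}\label{prop:kernel}
Let $u$ be irreducible, and let $F$ be differentiable at $A$. Then either $A>0$ and $\C=\{0\}$, or $\ker A=\R e$ and $\C=[0,\infty)e$ for a unit vector $e$. In the second case, for every sequence $\rho_k\to\infty$, positive multiples of $-\p_eu(\rho_k\,\cdot)$ subconverge to $V_1$, locally uniformly outside $\C$.
\end{proposition}

\begin{proof}
Let $e\in\ker A\setminus\{0\}$ and $v:=\p_eu$. Then $v\not\equiv0$ by irreducibility, and $v=O(|x|^{1-\delta})$ by Proposition \ref{prop:blowdown}. Choose $\beta$ with $\max\{\g_1,1-\delta\}<\beta<1$. By Lemma \ref{lem:comp} and (V1), for every $\rho_k\to\infty$, positive multiples of $v(\rho_k\,\cdot)$ subconverge to $V_1$ or to $-V_1$.

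Hence, for each compact connected $S\subset\Sp\setminus\C$, the function $v$ does not vanish on the connected set $\bigcup_{R\ge R_0}RS$ when $R_0$ is large. Its sign there does not depend on $S$. Replacing $e$ by $-e$, we may assume that it is negative. Then $\{v>0\}$ has density zero at infinity, and Lemma \ref{lem:liou}(ii) gives $v_+\equiv0$. That is, $e\in\C$.

Thus $\ker A=\C\cup(-\C)$. The unit sphere of $\ker A$ is then covered by the two closed sets $\pm\C\cap\Sp$, which are disjoint and opposite to each other. This forces $\dim\ker A\le1$, and the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:stat}}\label{sec:stat}

Part (i) follows from Section \ref{ssec:red} and Propositions \ref{prop:blowdown} and \ref{prop:kernel}. For (ii) and (iii), note that a solution of type $(A,e)$ is invariant along $Z=\ker A\cap e^\perp$. Restricting to $Z^\perp$, and leaving aside the slabs, we may assume that $n\ge2$ and that we are in one of two cases:
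\begin{enumerate}
\item[(E)] $A>0$ and $\C=\{0\}$;
\item[(P)] $\ker A=\R e_n$ and $\C=[0,\infty)e_n$.
\end{enumerate}
We write $x=(x',x_n)$.

\subsection{Uniqueness}
Assume that $F$ is differentiable at $A$. Set $x^0:=e_1$ in case (E) and $x^0:=-e_n$ in case (P).

\begin{lemma}\label{lem:jet}
Let $u_k,\tilde u_k$ be contracting, with $u_k(x^0)=\tilde u_k(x^0)$ and $\nabla u_k(x^0)=\nabla\tilde u_k(x^0)$ for all $k$. Then $u_k\equiv\tilde u_k$ for large $k$.
\end{lemma}

\begin{proof}
Suppose that $v_k:=u_k-\tilde u_k\not\equiv0$ along a subsequence. By Proposition \ref{prop:blowdown}, $v_k=O(|x|^{2-\delta})$ with $\delta>0$ independent of $k$. Choose $\beta$ with $\max\{\frac32,2-\delta\}<\beta<2$. The degrees $\g_j$ are integers or, if $n=2$ in case (P), half-integers. So Lemma \ref{lem:comp} gives a nonzero $V\in\V$, containing only degrees less than $2$, with $V(x^0)=0$ and $\nabla V(x^0)=0$.

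If $\dim\C\le n-2$, then $V$ is affine, and this is absurd. Otherwise $n=2$ and $\C$ is a ray. Change variables so that $\Lin=\Delta$, and use polar coordinates $(r,\varphi)$ with $\varphi\in(0,2\pi)$ measured from $\C$. Then
$$
V=c_1r^{1/2}\sin\tfrac\varphi2+c_2r\sin\varphi+c_3r^{3/2}\sin\tfrac{3\varphi}2,
$$
and $x^0$ lies on the ray $\varphi=\pi$. On this ray $V=c_1r^{1/2}-c_3r^{3/2}$ and $\p_\varphi V=-c_2r$. So all three coefficients vanish, again a contradiction.
\end{proof}

\begin{lemma}\label{lem:family}
Let $u$ be irreducible, with blow-down $p_A$ and recession cone $\C$. There are functions $u^s$, obtained from $u$ by translations and dilations, and a continuous function $q(s)$, both defined for large $s$, such that:
\begin{enumerate}[(i)]
\item $u^{s_k}$ is contracting whenever $s_k\to\infty$;
\item $q(s)>0$, and $q(s)\to0$ as $s\to\infty$;
\item $u^s(x^0)$ and $\nabla u^s(x^0)$ depend only on $F$, $A$ and the number $q(s)$.
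\end{enumerate}
\end{lemma}

\begin{proof}
We use repeatedly that $u$ is convex and that $s^{-2}u(s\,\cdot)\to p_A$ in $C^2$ near $x^0$.

\smallskip
\emph{Case (E).} For large $s$ there is a unique point $y(s)$ with $\nabla u(y(s))=sAe_1$. It depends continuously on $s$, and $y(s)=se_1+o(s)$. Set
$$
u^s(x):=s^{-2}u\big(y(s)+s(x-e_1)\big),\qquad q(s):=p_A(e_1)-u^s(e_1).
$$
Then (i) holds and $q(s)\to0$. Also $\nabla u^s(e_1)=Ae_1$, which gives (iii).

If $q(s_k)\le0$ for some $s_k\to\infty$, then Lemma \ref{lem:jet} applies to $u^{s_k}$ and $p_A-q(s_k)$. It shows that $u$ is a polynomial, which is false. So (ii) holds.

\smallskip
\emph{Case (P).} Let $\phi(s):=\inf_{x'}u(x',-s)$. This function is convex and nondecreasing, with $\phi(0)=0$ and $\phi(s)=o(s^2)$. For large $s$ the infimum is attained at a unique point $y(s)=(y'(s),-s)$, which depends continuously on $s$ and satisfies $y'(s)=o(s)$. So, for large $s$, $\phi$ is $C^1$ and positive, and
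$$
\nabla u(y(s))=-\phi'(s)e_n,\qquad\phi'(s)>0 .
$$
By the last assertion of Proposition \ref{prop:kernel}, $\phi'(\tau s)/\phi'(s)\to\tau^{\g_1}$ for each $\tau>0$. By dominated convergence,
$$
\frac{\phi(s)}{s\phi'(s)}=\int_0^1\frac{\phi'(\tau s)}{\phi'(s)}\,d\tau\longrightarrow\frac1{1+\g_1}.
$$
So $\rho(s):=(1+\g_1)\phi(s)/\phi'(s)$ satisfies $\rho(s)/s\to1$. Set
$$
u^s(x):=\rho(s)^{-2}u\big(y(s)+\rho(s)(x+e_n)\big),\qquad q(s):=\phi(s)/\rho(s)^2 .
$$
Since $y(s)+\rho(s)e_n=o(s)$, (i) holds, and (ii) is clear. Finally
$$
u^s(-e_n)=q(s),\qquad\nabla u^s(-e_n)=-(1+\g_1)\,q(s)\,e_n,
$$
which gives (iii).
\end{proof}

We can now prove part (iii) of the theorem. Let $u$ and $\tilde u$ be of the same type, and let $(u^s,q)$ and $(\tilde u^s,\tilde q)$ be given by Lemma \ref{lem:family}. The functions $q$ and $\tilde q$ are continuous and positive, and tend to zero. By the intermediate value theorem there are $s_k,\tilde s_k\to\infty$ with $q(s_k)=\tilde q(\tilde s_k)$. Then $u^{s_k}$ and $\tilde u^{\tilde s_k}$ have the same value and gradient at $x^0$, so by Lemma \ref{lem:jet} they coincide for large $k$. Thus $u$ and $\tilde u$ differ by a translation and a dilation. \qed

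\subsection{Existence}
Here $F$ need not be differentiable. We write $E_k,\theta_k$ for the quantities \eqref{eq:Etheta} associated with a solution $u_k$.

\smallskip
\emph{Case (E).} For large $k$, let $u_k$ solve \eqref{eq:obs} in $B_2$ with boundary values $p_A-1/k$. By comparison $p_A-1/k\le u_k\le p_A$. So $u_k(0)=0$, and $r_k:=\max_{\Lambda(u_k)}|x|$ tends to $0$. Also $r_k>0$, since otherwise $F(D^2u_k)=1$ a.e.\ and $u_k=p_A-1/k$. As $\theta_k(s)\le Cr_k/s$, estimate \eqref{eq:drift} gives
$$
E_k(r)\le C(1/k+r_k/r)^{1/2}\qquad\text{for }r\le1 .
$$
Hence $r_k^{-2}u_k(r_k\,\cdot)$ subconverges to a global solution $u=p_A+O(|x|^{3/2})$ that vanishes at $0$ and at a point of $\p B_1$. Since $A>0$, it is not a polynomial, so $\Lambda$ has interior points. Its recession cone lies in $\ker A=\{0\}$. Thus $u$ is of type $(A,0)$.

\smallskip
\emph{Case (P). Step 1: monotone local solutions.} Let $L:=\lambda_1/\lambda_0$ and
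$$
\mathcal D:=\{L|x'|^2<\tfrac34,\ |x_n|<2\}.
$$
For small $\e>0$, let $u^\e$ solve \eqref{eq:obs} in $\mathcal D$ with boundary values $g:=(p_A-\e x_n)_+$. The two functions
$$
p_A+2\e\qquad\text{and}\qquad p_A+\e\big((x_n-1)^2-L|x'|^2\big)
$$
are nonnegative, satisfy $F(D^2\cdot)\le1$, and lie above $g$ in $\mathcal D$. So they lie above $u^\e$, and in particular $u^\e(e_n)=0$. Also $u^\e\ge g$, so $\Lambda(u^\e)\subset\{p_A\le\e x_n\}$.

For $h>0$ we have $u^\e(\cdot+he_n)\le u^\e$ on the boundary of $\mathcal D\cap(\mathcal D-he_n)$. On the side this holds because $g$ is monotone, on the top because $u^\e\ge g$, and on the bottom because $u^\e\le p_A+2\e$. By comparison, $\p_nu^\e\le0$.

Let $z^\e$ be a point of $\Lambda(u^\e)$ with least last coordinate. Then $0\le z^\e_n\le1$ and $(z^\e)'\to0$ as $\e\to0$. Translating $z^\e$ to the origin and dilating by a fixed factor, we obtain solutions $u_k$ in $B_8$ such that
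$$
u_k\to p_A\text{ uniformly},\qquad u_k(0)=0,\qquad v_k:=-\p_nu_k\ge0,\qquad\Lambda(u_k)\subset\{x_n\ge0\}.
$$

\emph{Step 2: the scale of the tip.} Fix a small $\eta_0>0$ and let
$$
r_k:=\inf\{r>0:\ E_k\le\eta_0\text{ on }[r,8]\},
$$
so that $r_k\to0$. A point $x\in\Lambda(u_k)$ with $|x|\ge r_k$ satisfies $x_n\ge0$ and $p_A(x)\le\eta_0|x|^2$. So, if $\eta_0$ is small, Lemma \ref{lem:sub} applies to $s^{-2}u_k(s\,\cdot)$, with $\nu=-e_n$ and $R=2/s$, for every positive $s\in[r_k,1]$.

Its first estimate gives $v_k(-2e_n)\le Cs^\delta$. If $r_k=0$, this forces $v_k(-2e_n)=0$. Then $v_k\equiv0$ in $B_8\cap\{x_n<0\}$ by the strong maximum principle, and $u_k(-e_n)=u_k(0)=0$, which is false. So $r_k>0$ and $E_k(r_k)=\eta_0$. The second estimate, with $s=r_k$, gives
\begin{equation}\label{eq:Mk}
M_k(r):=r^{-1}\sup_{B_r}v_k\le C(r_k/r)^\delta+\e_k\,r\qquad\text{for }r_k\le r\le2,
\end{equation}
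where $\e_k:=\sup_{B_2}v_k\to0$.

\smallskip
\emph{Step 3: the limit.} Let $r_k\le r\le1$. If $x\in\Lambda(u_k)\cap B_r$, integrating $v_k$ along a vertical segment gives $u_k(x',-r)\le4r^2M_k(2r)$. On the other hand $F(D^2u_k)=1$ in $\{x_n<0\}$ and $E_k(3r)\le\eta_0$. So, by (b), the nonnegative function $u_k(\cdot,-r)$ is uniformly convex in $\{|x'|\le r\}$, provided $\eta_0$ is small. Hence the projection of $\Lambda(u_k)\cap B_r$ on $\R^{n-1}$ has diameter at most $CrM_k(2r)^{1/2}$, and
$$
\theta_k(r)\le CM_k(2r)^{(n-1)/(2n)} .
$$
Combining this with \eqref{eq:Mk} and \eqref{eq:drift}, we find $\delta'>0$ such that
$$
E_k(r)\le C(r_k/r)^{\delta'}+o(1)\qquad\text{for }r_k\le r\le\tfrac12,
$$
where $o(1)\to0$ as $k\to\infty$, uniformly in $r$.

So $r_k^{-2}u_k(r_k\,\cdot)$ subconverges to a global solution $u=p_A+O(|x|^{2-\delta'})$ with $u(0)=0$ and $\sup_{B_1}|u-p_A|=\eta_0$. It is not a polynomial, since it would then equal $p_A$. So $\Lambda$ has interior points. Moreover $\p_nu\le0$, and $F(D^2u)=1$ in $\{x_n<0\}$, so that $\Lambda\subset\{x_n\ge0\}$. The recession cone of $\Lambda$ therefore contains $e_n$ but not $-e_n$, and it lies in $\ker A$. Thus $u$ is of type $(A,e_n)$. \qed

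\section{Proof of Theorem~\ref{thm:par}}\label{sec:par}

Let $u$ be a global solution that is not stationary, and let $m>0$ be as in Lemma \ref{lem:convex}. Every blow-down satisfies $u_\infty\ge m|t|$. So $u(0,t)\ge m|t|/2$ for very negative $t$, and the nonincreasing function
$$
\sigma(R):=\sup\big\{|t|/\rho^2:\ \rho\ge R,\ (x,t)\in\Lambda\cap Q_\rho\big\}\in[0,1]
$$
tends to $0$ as $R\to\infty$ (we set $\sup\emptyset=0$). By Lemma \ref{lem:appendix}, for each $R\ge1$ there is a parabolic polynomial $P_R$ with
\begin{equation}\label{eq:PR}
\H(P_R)=1,\qquad\sup_{Q_R}|u-P_R|\le C\sigma(R)R^2 .
\end{equation}

\subsection{The coincidence set recedes almost linearly}
Let $I(s):=1+\int_0^s\sigma$, a concave nondecreasing function. For large $R$ we have $u>0$ in $Q_R\cap\{t\le-R^2/100\}$. So (b) and \eqref{eq:PR} give
$$
|\nabla u-\nabla P_R|\le C\sigma(R)R\qquad\text{on }\{0\}\times[-R^2/4,-R^2/16].
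$$
Since $\nabla P_R$ does not depend on $t$, the oscillation of $\nabla u$ on this segment is at most $C\sigma(R)R$. Summing over dyadic scales, $|\nabla u(0,-s^2)|\le CI(s)$. As $u$ is convex in $x$ and $u(0,-s^2)\ge ms^2/2$, we deduce that
\begin{equation}\label{eq:far}
(x,-s^2)\in\Lambda,\quad s\ge s_0\qquad\Longrightarrow\qquad s^2\le CI(s)|x| .
\end{equation}

Let $\rho\ge R\ge1$ and $(x,-s^2)\in\Lambda\cap Q_\rho$. Then $s\le\sqrt{\sigma(R)}\,\rho$. Also $s^2\le CI(s)\rho$, by \eqref{eq:far} if $s\ge s_0$ and trivially otherwise. Since $I(r)/r$ is nonincreasing, it follows that
$$
\sigma(R)\le\frac CR\,I\big(\sqrt{\sigma(R)}\,R\big)\qquad\text{for }R\ge1 .
$$

Given $\beta\in(0,1)$, choose $\eta\in(0,1)$ with $C\eta^\beta\le\beta$, and then $R_0\ge1/\eta$ with $\sigma(R_0)\le\eta^2$. Then $I'(R)\le CI(\eta R)/R$ for a.e.\ $R\ge R_0$. Take $N$ with $I(R)<NR^\beta$ on $[1,R_0]$. As long as this bound holds we have $I'(R)\le N\beta R^{\beta-1}$, so it holds for all $R\ge1$. We conclude that, for each $\beta\in(0,1)$,
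\begin{equation}\label{eq:rate}
\sigma(R)\le C_\beta R^{\beta-1},\qquad\Lambda\cap\{t\le-s_0^2\}\subset\big\{|x|\ge c_\beta|t|^{1-\beta/2}\big\}.
\end{equation}

\subsection{The polynomial $P$}
Fix $L>0$, let $\tau$ be large, and set $d:=c_\beta\tau^{1-\beta/2}$. By \eqref{eq:rate}, $u>0$ in $Q_d(0,-\tau)$, and this cylinder lies in $Q_{2d}$. Applying (b) to $u-P_{2d}$, we get
$$
[\tD^2u]_{C^{\alpha}(Q_{d/2}(0,-\tau))}\le C\sigma(2d)\,d^{-\alpha}\le Cd^{\,\beta-1-\alpha}.
$$
So the oscillation of $\tD^2u$ on $\{|x|\le2L\sqrt\tau,\ -4\tau\le t\le-\tau\}$ is at most
$$
C_L\,\tau^{\alpha/2}\,\tau^{-(1-\beta/2)(1+\alpha-\beta)}\le C_L\,\tau^{-1-\alpha/4},
$$
provided $\beta$ is small in terms of $\alpha$.

Summing over dyadic values of $\tau$, we see that $\tD^2u$ has a limit as $t\to-\infty$. By Lemma \ref{lem:convex} this limit is $(A,-m)$ for some $A\ge0$, and $F(A)+m=1$. Moreover, for very negative $t$,
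$$
|D^2u-A|+|\p_tu+m|\le C_L|t|^{-1-\alpha/4}\qquad\text{if }|x|\le L\sqrt{|t|}.
$$
The right hand side is integrable in $t$. Hence $u(x,t)+mt$ converges as $t\to-\infty$ to a function with Hessian $A$, with an error $O(|t|^{-\alpha/4})$ in this region. This proves \eqref{eq:asP}.

\subsection{Uniqueness, existence and symmetry}
Suppose that two global solutions $u,\tilde u$ satisfy \eqref{eq:asP} with the same $P$. For $\e>0$, the subsolution $(|u-\tilde u|-\e)_+$ vanishes in $\{|x|\le L\sqrt{|t|},\ t\le-\tau_L\}$, for every $L$ and a suitable $\tau_L$. So its positivity set has density zero, and it vanishes by Lemma \ref{lem:liou}(ii). Thus $u\equiv\tilde u$ wherever both are defined.

Now let $P=p_A-\ell$ be given, where $\ell=mt+b\cdot x+c$, $A\ge0$, $m>0$ and $F(A)+m=1$. Choose $\kappa>0$ with $\kappa\lambda_1|b|^2\le m$, and set
$$
\Psi(s):=\kappa^{-1}e^{\kappa s}\quad\text{for }s\le0,\qquad\Psi(s):=\kappa^{-1}+s\quad\text{for }s\ge0 .
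$$
Then $\Psi\in C^{1,1}$, $\Psi(s)\ge s_+$ and $0\le\Psi''\le\kappa\Psi'$. So $\bar u:=P+\Psi(\ell)$ satisfies $\bar u\ge P_+$ and
$$
\H(\bar u)\le1+\lambda_1|b|^2\Psi''(\ell)-m\Psi'(\ell)\le1 .
$$
The solutions of \eqref{eq:obs} in $B_k\times(-k,k)$ with boundary values $P_+$ lie between $P_+$ and $\bar u$. They subconverge to a global solution in $\R^{n+1}$ with $0\le u-P\le\Psi(\ell)$, and this solution satisfies \eqref{eq:asP}.

Finally, condition \eqref{eq:asP} is preserved when $u$ and $P$ undergo the same translation or dilation. A translation in $x$ removes the component of $b$ orthogonal to $\ker A$, a translation in $t$ removes $c$, and a dilation makes $|b|$ equal to $0$ or $m$. This gives the stated form of $P$. By uniqueness, $u$ inherits the invariances of $P$: under dilations if $e=0$, and under $(x,t)\mapsto(x-se,t+s)$ if $|e|=1$. If $e=0$, then $P$ itself is a global solution in $\{t<0\}$, so $u=P$ there. \qed

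\section{Appendix: Approximation by polynomials}

The estimates below follow from Caffarelli's iteration \cite[Chapter 8]{CC}, in the form used in the appendix of \cite{FS2}.

Let $u$ be a solution in a neighbourhood of $\overline{Q}_r$, and let $h$ solve $\H(h)=1$ in $Q_r$ with $h=u$ on the parabolic boundary. Let $P$ be a parabolic polynomial with $\H(P)=1$ and $|u-P|\le\e r^2$ in $Q_r$. By the maximum principle $|h-P|\le\e r^2$ in $Q_r$. So, by (b), the parabolic Taylor polynomial $P'$ of $h$ at the origin satisfies $\H(P')=1$, and for a universal $\mu\in(0,\frac12)$,
\begin{equation}\label{eq:step}
(\mu r)^{-2}\sup_{Q_{\mu r}}|u-P'|\le\frac\e2+Cr^{-2}\sup_{Q_r}|u-h|,\qquad|D^2P'-D^2P|\le C\e .
\end{equation}
For stationary solutions the same holds in balls, with polynomials independent of $t$.

\begin{lemma}\label{lem:appendix}
Estimates \eqref{eq:drift} and \eqref{eq:PR} hold.
\end{lemma}

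\begin{proof}
We begin with \eqref{eq:PR}. Since $\Lambda\cap Q_r\subset\{t\ge-\sigma(r)r^2\}$, comparison gives
$$
0\le u-h\le(t+\sigma(r)r^2)_+\le\sigma(r)r^2\qquad\text{in }Q_r .
$$
Let $\e(r)$ be the minimum of $r^{-2}\sup_{Q_r}|u-P|$ among parabolic polynomials with $\H(P)=1$. It is bounded for $r\ge1$, as the choice $P=-t$ shows. By \eqref{eq:step}, $\e(\mu r)\le\frac12\e(r)+C\sigma(r)$. Iterating from infinity and using that $\sigma$ is nonincreasing, we get $\e(R)\le C\sigma(R)$.

To prove \eqref{eq:drift}, call $\omega$ the quantity in parentheses there. Since $u(0)=0$, the function $E$ is universally bounded on $(0,R]$, so we may assume $\omega\le1$. By the ABP estimate, $|u-h|\le C\theta(s)s^2$ when $h$ is the replacement of $u$ in $B_s$.

Let $r_j:=\mu^jR$, and let $J$ be such that $r_{J+1}<r\le r_J$. Starting from $P_0:=p_A$, \eqref{eq:step} produces polynomials $P_j$ for which $\e_j:=r_j^{-2}\sup_{B_{r_j}}|u-P_j|$ satisfies
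$$
\e_{j+1}\le\tfrac12\e_j+C\theta(r_j),\qquad|D^2P_{j+1}-D^2P_j|\le C\e_j .
$$
Since $\theta(r_j)\le2\theta(s)$ for $s\in[r_j,2r_j]$, summation gives $\sum_{j\le J}\e_j\le C\omega$. Therefore $|D^2P_J-A|\le C\omega$, and there is an affine function $\ell$ with
$$
|u-p_A-\ell|\le C\omega r_J^2\qquad\text{in }B_{r_J}.
$$
As $|u-p_A|\le C|x|^2$, we have $|\ell|\le C\omega r_J^2$ in the ball of radius $\sqrt\omega\,r_J$. Hence $|\ell|\le C\sqrt\omega\,r_J^2$ in $B_{r_J}$, and \eqref{eq:drift} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} A. Audrito, T. Kukuljan, Regularity theory for fully nonlinear parabolic obstacle problems, arXiv:2208.14791.

\bibitem{CC} L. Caffarelli, X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem{CPS} L. Caffarelli, A. Petrosyan, H. Shahgholian, Regularity of a free boundary in parabolic potential theory, \emph{J. Amer. Math. Soc.} 17 (2004).

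\bibitem{CL} Y. Cao, D. Li, Global solutions to the fully nonlinear obstacle problem, arXiv:2610.15313.

\bibitem{DF} E. DiBenedetto, A. Friedman, Bubble growth in porous media, \emph{Indiana Univ. Math. J.} 35 (1986).

\bibitem{EFW} S. Eberle, A. Figalli, G. S. Weiss, Complete classification of global solutions to the obstacle problem, \emph{Ann. of Math.} 201 (2025).

\bibitem{ESW} S. Eberle, H. Shahgholian, G. S. Weiss, On global solutions of the obstacle problem, \emph{Duke Math. J.} 172 (2023).

\bibitem{FS1} A. Figalli, H. Shahgholian, A general class of free boundary problems for fully nonlinear elliptic equations, \emph{Arch. Ration. Mech. Anal.} 213 (2014).

\bibitem{FS2} A. Figalli, H. Shahgholian, A general class of free boundary problems for fully nonlinear parabolic equations, \emph{Ann. Mat. Pura Appl.} 194 (2015), 1123--1134.

\bibitem{FrS} A. Friedman, M. Sakai, Characterization of null quadrature domains in $\R^N$, \emph{Indiana Univ. Math. J.} 35 (1986).

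\bibitem{Red} Global solutions of fully nonlinear obstacle problems: Convexity, blow-downs, and irreducible reduction, preprint, arXiv:2612.26091.

\bibitem{Ham} F. S. Ham, Shape-preserving solutions of the time-dependent diffusion equation, \emph{Quart. Appl. Math.} 17 (1959).

\bibitem{HC} G. Horvay, J. W. Cahn, Dendritic and spheroidal growth, \emph{Acta Metall.} 9 (1961).

\bibitem{Lee} K.-A. Lee, \emph{Obstacle problems for the fully nonlinear elliptic operators}, Ph.D. thesis, New York University, 1998.

\bibitem{Sa} M. Sakai, Null quadrature domains, \emph{J. Analyse Math.} 40 (1981).

\bibitem{SY} O. Savin, H. Yu, Regularity of the singular set in the fully nonlinear obstacle problem, \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem{Si} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} 5 (1997).

\bibitem{W} L. Wang, On the regularity theory of fully nonlinear parabolic equations I, II, \emph{Comm. Pure Appl. Math.} 45 (1992).

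\end{thebibliography}

\end{document}
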